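\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ex}{\mathbf{E}}

\begin{document}

\title{Rapid mixing for planar graphs and graphs on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1996 Denise, Vasconcellos and Welsh introduced a Markov chain on labelled planar graphs with $n$ vertices: choose a pair of vertices, delete the edge between them if it is present, and otherwise insert it if planarity allows. We prove that this chain mixes in polynomial time. The result extends to every positive weight per edge, and to graphs embeddable in any fixed surface, orientable or not. The main step is to take a random planar graph apart by deletions and contractions so that its law, at every stage, exceeds the equilibrium law by at most a polynomial factor. The proofs use the asymptotic enumeration of planar graphs, a bijection with binary trees, and surgery along geodesics.
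\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper shows that the simplest Markov chain on planar graphs, which inserts or deletes one edge at a time, reaches equilibrium in polynomial time. This holds for every edge weight and on every fixed surface.

Graphs are simple and labelled, and an embedding is not regarded as part of a graph. Let $\Omega_n$ be the set of planar graphs on $[n]=\{1,\dots,n\}$. Fix $y>0$, give a graph $G$ with $e(G)$ edges the weight $w(G)=y^{e(G)}$, and let $\pi_n$ be the probability measure on $\Omega_n$ proportional to $w$. A move of the \emph{edge dynamics} chooses a uniform pair of vertices and deletes the edge between them if there is one. It then inserts that edge with probability $y/(1+y)$, provided the result lies in $\Omega_n$. The stationary law is $\pi_n$. The \emph{mixing time} $\tau_n(\epsilon)$ is the number of moves needed, from the worst initial graph, to come within $\epsilon$ of $\pi_n$ in total variation.

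For $y=1$ this is the lazy version of the chain with which Denise, Vasconcellos and Welsh \cite{DVW} began the study of random planar graphs. Much has since been learned about the stationary law. McDiarmid, Steger and Welsh \cite{MSW} established its basic properties. Gim\'enez and Noy \cite{GN} found the asymptotic number of planar graphs and the limit law of the number of edges; as $y$ varies, the typical ratio of edges to vertices takes every value in $(1,3)$. The rate of convergence of the chain has remained open, and the efficient samplers of Bodirsky, Gr\"opl and Kang \cite{BGK} and of Fusy \cite{Fusy} are based instead on recursive decompositions. To our knowledge, no polynomial bound was known for any $y$.

\begin{theorem}\label{th:main}
For every $y>0$ there is a constant $C$ such that, for all $n\ge2$ and $0<\epsilon\le1/2$, the edge dynamics on planar graphs has spectral gap at least $n^{-C}$, and
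$$
\tau_n(\epsilon)\le n^C\log(1/\epsilon).
$$
For $n\ge5$, the same holds for the original, non-lazy chain of Denise, Vasconcellos and Welsh.
\end{theorem}

To prove this we must transform one random planar graph into another without passing through unlikely graphs. Simply cutting out a large region does not work, since it leaves a very long face. The following structural result provides a way around this.

A \emph{step} consists in deleting an edge, contracting an edge that lies in no triangle, doing both in this order, or deleting an isolated vertex. A contracted edge keeps the label of one of its ends. A \emph{dismantling} of $G$ is a sequence of graphs leading by steps from $G$ to the graph with no vertices. We say that it \emph{visits} $H\in\Omega_k$ if one of its terms becomes $H$ when its vertices are renumbered in increasing order.

\begin{theorem}\label{th:dismantle}
One can assign a dismantling to every planar graph so that the following holds. For every $y>0$ there is a constant $C$ such that, if $n\ge2$ and $G$ has law $\pi_n$, then
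$$
\Pr\{\text{the dismantling of $G$ visits $H$}\}\le n^C\,\pi_k(H)
$$
for all $k\le n$ and all $H\in\Omega_k$. If $G$ is connected, so are all the non-empty terms of its dismantling.
\end{theorem}

The bound holds for every $H$, however atypical, and this is what a spectral gap requires.

Next let $\Omega_n(S)$ be the set of graphs on $[n]$ that embed in a closed surface $S$. These graphs were counted by Chapuy, Fusy, Gim\'enez, Mohar and Noy \cite{CFGMN}. The edge dynamics on $\Omega_n(S)$ is defined as before.

\begin{theorem}\label{th:surface}
For every surface $S$, orientable or not, and every $y>0$, there is a constant $C$ such that, for all $n\ge2$ and $0<\epsilon\le1/2$, the edge dynamics on $\Omega_n(S)$ has spectral gap at least $n^{-C}$ and mixing time at most $n^C\log(1/\epsilon)$.
\end{theorem}

Embeddability in a fixed surface can be tested in linear time \cite{Mohar}, so we obtain the following.

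\begin{corollary}
For every surface $S$, a graph in $\Omega_n(S)$ can be sampled within total variation distance $\epsilon$ of the uniform law in time polynomial in $n$ and $\log(1/\epsilon)$.
\end{corollary}

Several ideas in the proofs have earlier sources. We bound the gap by the path method of Diaconis and Stroock \cite{DSt} and Sinclair \cite{Sin}. The closest work is that of Caraceni and Stauffer \cite{CS1} and Caraceni \cite{Car}, who proved polynomial mixing for flips of quadrangulations and for edge rotations of maps; see Budzinski \cite{Bud} for a lower bound on triangulations. From \cite{CS1,Car} we take the plan of shrinking one random object while growing another, and the principle that pruning an encoding tree should collapse a face. For trees and several families of maps, one can shrink while preserving the uniform law exactly \cite{LW,CS2}. We know of no such scheme for graphs.

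Theorem~\ref{th:dismantle} replaces exactness by two ordering rules. Inside a 3-connected component, encoded by the binary tree of Fusy, Poulalhon and Schaeffer \cite{FPS}, we remove taller subtrees first, in the spirit of register allocation \cite{SU}. Between components, we work in portions of more than $n^{2/3}$ vertices. The exponent $-7/2$ of \cite{GN} makes such portions so rare that any number of them can be forgotten at a bounded total cost. Finally, the surgery used for surfaces follows the slitting and sewing along leftmost geodesics of Bettinelli \cite{Bet} and of Bouttier and Guitter \cite{BG}.

Section~\ref{sec:pre} collects the results we quote. Section~\ref{sec:three} treats 3-connected graphs, and Section~\ref{sec:dis} proves Theorem~\ref{th:dismantle}. Theorems~\ref{th:main} and~\ref{th:surface} are proved in Sections~\ref{sec:sphere} and~\ref{sec:surf}.

\section{Preliminaries}\label{sec:pre}

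Implied constants may depend on $y$ and on the surface. For a real function $f$ on $\Omega=\Omega_n(S)$, put
$$
\cE(f)=\sum_{G\in\Omega}\ \sum_{e\in E(G)}w(G)\bigl(f(G)-f(G-e)\bigr)^2 .
$$
The edge dynamics is an average of orthogonal projections, so it is reversible and its spectrum is non-negative. Its Dirichlet form is $\cE(f)$ divided by $(1+y)\binom n2w(\Omega)$, and every stationary probability is at least $e^{-O(n\log n)}$. By the standard bounds in \cite[Chapters 12 and 13]{LP}, our claims about the edge dynamics follow once we find, for each $f$, a number $\mu$ with
\begin{equation}\label{eq:poincare}
\sum_{G\in\Omega}w(G)(f(G)-\mu)^2\le n^{O(1)}\,\cE(f).
\end{equation}
The chain is irreducible, so it is enough to do this for large $n$.

We turn to enumeration. A \emph{network} is a connected graph with two ordered poles that is planar and 2-connected once the poles are made adjacent; a single edge counts as a network. Let $C(x,y)$ and $D(x,y)$ be the exponential generating functions of connected planar graphs and of networks, where poles are unlabelled.

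\begin{prop}[Gim\'enez and Noy \cite{GN}, using \cite{BGW}]\label{prop:GN}
For every $y>0$ there is $\rho>0$ such that the total weights of planar graphs and of connected planar graphs on $[n]$ are both $\Theta(n^{-7/2}\rho^{-n}n!)$. Moreover, for some $t\in(0,1)$,
\begin{equation}\label{eq:xz}
x:=\rho\,C'(\rho,y)=\frac{(1+3t)(1-t)^3}{16t^3},\qquad
z:=D(x,y)=\frac{3t^2}{(1-t)(1+3t)},
\end{equation}
where the derivative is in the first variable.
\end{prop}

From now on $\rho$, $x$ and $z$ denote these numbers. A \emph{1-piece} is a connected planar graph with one distinguished vertex, its pole. A \emph{2-piece} is a network with a 1-piece attached at every vertex other than the poles. Equivalently, it is a connected graph with two poles that stays planar when the poles are made adjacent, and in which every component left by deleting the poles is adjacent to both of them.

The vertices of a piece other than its poles form its \emph{interior}, and their number is its \emph{size}. A piece with interior $[j]$ and $m$ edges has \emph{mass} $\rho^jy^m/j!$.

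\begin{lemma}\label{le:mass}
The 1-pieces have total mass $x/\rho$, and the 2-pieces have total mass $z$. The pieces of size at least $s\ge1$ have total mass $O(s^{-3/2})$.
\end{lemma}

\begin{proof}
The first assertion is (\ref{eq:xz}). A 1-piece of size $j$ is a connected planar graph on $j+1$ vertices, so these pieces have mass $O(j^{-5/2})$. Making the poles adjacent maps 2-pieces of size $j$, at most two to one, to connected planar graphs on $j+2$ vertices containing a specified edge. By symmetry, such graphs carry a fraction $O(1/j)$ of the total weight. The mass is again $O(j^{-5/2})$.
\end{proof}

To \emph{decorate} a graph is to replace each edge by a 2-piece and to attach a 1-piece at each vertex, except at its poles if it has any. These edges and vertices are its \emph{slots}. The decomposition of networks due to Trakhtenbrot (see \cite{Walsh}) gives the following alternative.

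\begin{prop}\label{prop:trak}
A 2-piece with non-adjacent poles $a,b$ and connected interior is a decoration either of a path of length two from $a$ to $b$, or of $K-ab$ for a 3-connected planar graph $K$ containing the edge $ab$.
\end{prop}

The \emph{angular graph} of a cellularly embedded graph $K$ has a black vertex for each vertex of $K$, a white vertex for each face, and an edge for each corner. Its faces are quadrangles, and $K$ is its \emph{diagonal graph}, obtained by joining the two black vertices of each quadrangle. An embedded bipartite graph is \emph{irreducible} if it has no multiple edges and each of its 4-cycles bounds a face.

The \emph{face-width} of an embedded graph is the least number of points in which it meets a non-contractible closed curve; it is infinite on the sphere. For a cellular embedding it is half the length of a shortest non-contractible cycle of the angular graph.

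\begin{prop}\label{prop:top}
\emph{(i)} A cellularly embedded graph with at least four vertices is simple, 3-connected and of face-width at least three if and only if its angular graph is irreducible \cite[Chapter 5]{MT}.

\emph{(ii)} Let a graph be embedded with face-width $k\ge3$ in a connected surface other than the sphere. Then one of its components is a decoration of a 3-connected graph $K$, embedded in that surface with face-width $k$. The graph $K$ is the only non-planar 3-connected component, and the decoration is unique \cite{RV,MT}.

\emph{(iii)} The number of embeddings of face-width at least three of a 3-connected graph in a surface $S$ is bounded in terms of $S$ \cite{MR}.
\end{prop}

Finally we recall the bijection of \cite{FPS}. A \emph{binary tree} is an unrooted plane tree whose vertices, called \emph{nodes}, are brought to degree three by dangling half-edges, called \emph{stems}. Walk around the tree. Whenever a stem is followed by three sides of complete edges, extend it to the end of the third, forming a quadrangle. When this is no longer possible, surround the figure with a hexagon, and attach the remaining stems to it so that all inner faces are quadrangles. The result is the \emph{closure} $Q(T)$ of the tree $T$.

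\begin{prop}[Fusy, Poulalhon and Schaeffer \cite{FPS}]\label{prop:FPS}
For $m\ge1$, closure is a bijection from binary trees with $m$ nodes to irreducible dissections of a hexagon into quadrangles with $m$ inner vertices.
\end{prop}

\section{Analysis of 3-connected graphs}\label{sec:three}

Our binary trees have their nodes properly coloured black and white. The colouring extends to $Q(T)$. Let $P(T)$ be the diagonal graph of the inner faces of $Q(T)$, and call the three black vertices of the hexagon its \emph{terminals}. If $T$ is a single white node, then $P(T)$ is a triangle.

We first show that decorations do not hide the tree.

\begin{lemma}\label{le:decode}
The graph $P(T)$ is simple. Each non-terminal vertex is joined to the terminals $a,b,d$ by three paths having no other vertex in common. A decoration of $P(T)-ab$, with $a,b,d$ marked, determines $T$, the vertices of $P(T)$ and the pieces, up to a bounded number of possibilities.
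\end{lemma}

\begin{proof}
If two faces of $Q(T)$ had the same pair of opposite vertices, these vertices would have three common neighbours. One of the resulting 4-cycles would enclose a vertex. Hence $P(T)$ is simple.

Place a black vertex $o$ outside the hexagon and join it to the three white vertices of the hexagon. We obtain the angular graph of the plane graph $P^+$ that consists of $P(T)$ and the edges $oa,ob,od$. Suppose that at most two vertices separate a non-terminal vertex from $o$ in $P^+$. Then a closed curve meeting $P^+$ only at these vertices does so too. It gives a cycle of length at most four in $Q(T)$ that encloses a vertex, which is impossible. Menger's theorem now gives the three paths.

These paths persist in a decoration of $P(T)-ab$, whereas the interior of a piece is separated from the terminals by at most two vertices. This identifies the vertices of $P(T)$. It then identifies the pieces and the edges, apart from the possible edge $ab$. Adding to $P^+$ the missing edges between terminals gives a 3-connected plane graph. By Whitney's theorem, the embedding of $P^+$ is therefore known up to reflection. It determines $Q(T)$, and hence $T$ by Proposition~\ref{prop:FPS}.
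\end{proof}

To \emph{prune} a node that carries exactly two stems is to delete it, turning its third edge into a stem.

\begin{lemma}\label{le:prune}
Let $T'$ be obtained from $T$ by pruning a node $c$. If $c$ is white, then $P(T')$ is obtained from $P(T)$ by deleting an edge. If $c$ is black, it is obtained by contracting $c$ into a neighbour, along an edge that lies in no triangle. The terminals are unchanged.
\end{lemma}

\begin{proof}
Walk around $T$ indefinitely and give integer labels to the corners met. The label decreases by one along each side of a complete edge, and increases by two across each stem. A tree with $m$ nodes has $m+2$ stems, so a full turn adds six. Denote the vertices of the hexagon by $h_j$, with $j$ taken modulo six.

For a suitable numbering of the hexagon, the closure obeys the following rule. A stem preceded by a corner of label $i$ is attached to the first later corner of label $i-1$, or to $h_{i-1}$ if there is none. Indeed, a stem followed by three sides behaves, once closed, as a single side leading from $i$ to $i-1$. This gives the rule for closed stems by induction. Two consecutive remaining stems are separated by $r\le2$ sides. So the labels after such a stem never fall below $i$, and the next one is attached $2-r$ places further along the hexagon.

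Let $p$ be the node adjacent to $c$. Near $c$ the corners and their labels are
$$
p\,(i),\quad c\,(i-1),\quad c\,(i+1),\quad c\,(i+3),\quad p\,(i+2).
$$
Pruning removes the middle three and changes no other label. For $j\le i$, let $v_j$ be the vertex at the first subsequent corner of label $j$, or $h_j$ if there is none. The two stems of $c$ end at $v_{i-2}$ and $v_i$. Also, $v_j$ is adjacent to $v_{j-1}$, through the side or stem that follows its corner, or along the hexagon.

Put $c'=v_{i-1}$. We have $c'\ne c$, because later corners of $c$ have labels at least $i+5$. We have $v_i\ne v_{i-2}$, because there are no multiple edges. Thus $c\,v_i\,c'\,v_{i-2}$ is a 4-cycle, and it bounds a face.

In $Q(T')$ the new stem at $p$ ends at $c'$. So do the stems that previously ended at $c$, since they all ended at the corner $c\,(i-1)$. No other stem is affected. Hence the graph $Q(T')$ is obtained from $Q(T)$ by collapsing the face above, identifying $c$ with $c'$. The other faces correspond, since the inner faces of a closure are exactly its 4-cycles.

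In the diagonal graph this is a deletion if $c$ is white, and the contraction of $cc'$ if $c$ is black. In the latter case $cc'$ lies in no triangle, because $P(T')$ is simple.
\end{proof}

We now fix the order of pruning. Root $T$ at a corner of a white node. The \emph{height} of a subtree is the largest number of nodes on a descending path in it. To process a node, first process its children in order of decreasing height of their original subtrees, breaking ties by the order around the tree. Then prune the node, unless it is the root. Write $T\succeq T'$ if the rooted tree $T'$ occurs while the root of $T$ is processed.

\begin{lemma}\label{le:order}
Give weight $xz$ to each black node and $z$ to each white node. If $T'$ has $m$ nodes, then
$$
\sum_{T\succeq T'}\ \prod_{c\in T\setminus T'}\mathrm{weight}(c)\le (2m)^{O(1)} .
$$
\end{lemma}

\begin{proof}
Let $U$ and $V$ be the total weights of the possible subtrees with a black and a white top node. They form the least non-negative solution of
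$$
U=xz(1+V)^2,\qquad V=z(1+U)^2 .
$$
By (\ref{eq:xz}), one solution is $\bigl(\frac1{3t},\frac{1+3t}{3(1-t)}\bigr)$, and it satisfies $4UV=(1+U)(1+V)$. Hence $U$ and $V$ are finite, and
\begin{equation}\label{eq:crit}
\frac{2U}{1+U}\cdot\frac{2V}{1+V}\le1 .
\end{equation}
Let $(1+U)u_i$ and $(1+V)v_i$ be the corresponding weights of subtrees of height at least $i$. Decomposing at the top node gives
$$
u_{i+1}=\frac{2U}{1+U}\,v_i\Bigl(1-\frac{v_i}2\Bigr),\qquad
v_{i+1}=\frac{2V}{1+V}\,u_i\Bigl(1-\frac{u_i}2\Bigr).
$$
By (\ref{eq:crit}) we have $u_{i+2}\le u_i(1-u_i/2)$, so $1/u_{i+2}\ge1/u_i+1/2$. Thus $u_i=O(1/i)$, and likewise $v_i=O(1/i)$.

Suppose $T\ne T'$, and choose the stem of $T'$ created by the last pruning, in at most $m+2$ ways. Let $p_1,\dots,p_l$ be the nodes from this stem up to the root. Apart from the subtree that this stem replaces, every maximal missing subtree hangs from some $p_i$. It was processed before the subtree of $p_i$ containing the last pruned node, and that subtree had height at least $i$. So it has height at least $i$ too. Each $p_i$ has at most two such subtrees. The sum is therefore at most
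$$
1+O(m)\prod_{i=1}^{m}\bigl(1+O(1/i)\bigr)^2\le(2m)^{O(1)}. \qedhere
$$
\end{proof}

\section{Dismantling planar graphs}\label{sec:dis}

We shall count the ways of undoing part of a dismantling. A \emph{rule} $\mathcal R$ assigns to each graph $H$ in its domain a family $\mathcal R(H)$ of graphs whose vertex sets contain $V(H)$, in a way that commutes with relabelling. Its \emph{cost} is
$$
\sup_H\ \sum_{j\ge0}\frac{\rho^j}{j!}
\sum_{\substack{G\in\mathcal R(H)\\ V(G)=V(H)\cup W_j}}y^{e(G)-e(H)},
$$
where $W_j$ is any set of $j$ new labels. The cost of a union of rules is at most the sum of their costs. The cost of a composition is at most their product, as one sees by distributing the new labels between the two rules. By Lemma~\ref{le:mass}, inserting an arbitrary piece at a specified vertex, edge or pair of vertices costs $O(1)$.

A \emph{limb} is a piece with non-empty connected interior and no edge between poles. For a set $B$ of vertices of a graph $G$, let $G\langle B\rangle$ consist of the edges meeting $B$, with the neighbours of $B$ outside $B$ as poles. We call $B$ a \emph{branch} of $G$ if $G\langle B\rangle$ is a limb and $B$ contains no pole of $G$. A branch is determined by one of its vertices and its one or two neighbours.

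We shall define the \emph{$n$-runs} on a limb of size at most $n$. Each is a sequence of steps that passes only through limbs with the same poles, and ends at a limb of size one. The definition leaves some choices free, and we allow all of them, so that the notion commutes with relabelling.

A run on $G\langle B\rangle$ is also a sequence of steps in $G$. Indeed, an additional triangle on a contracted edge would have to contain both poles of the limb, and then the contraction would make them adjacent in the limb. To \emph{erase} $B$ is to perform a run on $G\langle B\rangle$ and then remove the last vertex by one more step, leaving its neighbours adjacent if there are two. If $G$ is a limb and $B$ is not its whole interior, then all graphs met while erasing $B$ are limbs.

\medskip
\noindent\emph{Definition of runs.}
A 1-run does nothing. Let $n\ge2$ and $s=\lfloor n^{2/3}\rfloor$. An $n$-run on a limb $L$ proceeds in \emph{rounds}. Some vertices and edges of the current graph $G$ are \emph{scarred}; initially none are. A branch is \emph{heavy} if it has more than $s$ vertices, or contains a scarred vertex or an end of a scarred edge, or is the whole interior.

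A round chooses an inclusion-minimal heavy branch $B$ and reduces it to one vertex. It does so by viewing $G\langle B\rangle$ as a decorated graph. To \emph{clear} a slot is to erase, one at a time and by $s$-runs, the components of the interior of its piece. This leaves a bare edge or vertex. These components are branches properly contained in $B$ at the start of the round, so they do have size at most $s$. There are two cases.

\smallskip
\emph{Case 1: $G\langle B\rangle$ is a decoration of a limb of size one.} Clear its slots, of which there are at most three. This case applies whenever $B$ has only one neighbour, since any vertex of $B$ adjacent to that neighbour can serve as the interior vertex.

\smallskip
\emph{Case 2: otherwise.} By Proposition~\ref{prop:trak}, $G\langle B\rangle$ is a decoration of $K-ab$, where $K$ is 3-connected and $a,b$ are the poles. Embed $K$ in the sphere, and let $ad$ be an edge next to $ab$ around $a$. Delete from the angular graph the edge representing the corner between them. Two quadrangles merge into a hexagon, and we obtain an irreducible dissection. By Proposition~\ref{prop:FPS},
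$$
K-ab-ad=P(T)
$$
for a binary tree $T$, with terminals $a,b,d$. The tree has a white node, since $K$ has at least four faces. Root it at such a node.

Clear the slot $ad$ and delete this edge. Then prune $T$ in the order fixed in Section~\ref{sec:three}, so that after each pruning the limb is a decoration of $P(T')-ab$, where $T'$ is the current tree. A pruning is carried out as follows.
\begin{enumerate}
\item Clear the slots that are about to disappear. These are the edge given by Lemma~\ref{le:prune}, the pruned node if it is black, and the edge that the contraction would turn into $ab$, if there is one.
\item Delete this last edge, if there is one, and perform the deletion or contraction of Lemma~\ref{le:prune}. This is a single step.
\end{enumerate}
If the pruning only deletes $ab$, nothing is done. By Lemma~\ref{le:decode}, every decoration of $P(T')-ab$ is a limb. When only the root remains, the limb is a decoration of the path $adb$, and we clear its three slots.

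\smallskip
In both cases $B$ has become a single vertex. If $B$ was the whole interior, the run ends. Otherwise we remove that vertex as in an erasure. We scar its neighbour if it had one, or the edge between its neighbours if it had two, and begin a new round.

\begin{lemma}\label{le:cost}
Let $\kappa(n)$ be the cost of the rule that assigns to a limb $H$ all limbs of size at most $n$ having an $n$-run through $H$. Then $\kappa(n)\le n^{O(1)}$.
\end{lemma}

\begin{proof}
The following holds at the start of every round.
\begin{quote}
The initial limb $L$ is obtained from the current graph by attaching a 1-piece of size greater than $s$ at every scarred vertex, and replacing every scarred edge by a 2-piece of size greater than $s$.
\end{quote}
To see that this is preserved, restore in $G\langle B\rangle$ the pieces at its scarred edges and interior vertices. If the round is not the last, we get a limb of size greater than $s$, since $B$ is heavy. The new scar represents the union of this limb with whatever that vertex or pair of vertices represented before. This union is again a piece.

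Now let $H$ occur in an $n$-run on $L$. We recover $L$ in four stages, some of which may be void. All graphs involved have at most $n+2$ vertices.

\emph{First stage.} If a branch is being erased by an $s$-run, specify the branch and return to the beginning of its erasure. This costs $n^{O(1)}\kappa(s)$.

\emph{Second stage.} Return to the most recent of the following moments: the start of the round, the end of the deletion of $ad$, the end of a pruning. Since then we have only erased branches, in at most three slots. In each slot the loss is repaired by attaching one 1-piece, or by replacing one edge with a 2-piece. This costs $n^{O(1)}$.

\emph{Third stage.} If we are not yet at the start of the round, the active limb is a decoration of $P(T')-ab$. Specify this limb and its terminals. By Lemma~\ref{le:decode} there are $O(n)$ possibilities for the rooted tree $T'$, which has $O(n)$ nodes. Choose $T\succeq T'$. This determines all the prunings, and hence which slots of $P(T)$ have survived. Their pieces are known.

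Each node of $T\setminus T'$ accounts for one lost edge, whose 2-piece contributes mass $z$. Each black node also accounts for a lost vertex and its 1-piece, which contribute $\rho\cdot x/\rho=x$. At most two further 2-pieces are missing, those of $ad$ and of an edge that has become $ab$. By Lemma~\ref{le:order}, returning to the start of the round costs $n^{O(1)}$.

\emph{Fourth stage.} Choose the scars and their pieces. There are $O(n)$ vertices and edges, and the pieces of size greater than $s$ have mass $O(1/n)$ by Lemma~\ref{le:mass}. The cost is
$$
\bigl(1+O(1/n)\bigr)^{O(n)}=O(1).
$$

Hence there is a constant $A$ with $\kappa(n)\le n^A\kappa(\lfloor n^{2/3}\rfloor)$ for all $n\ge2$. Since $\kappa(1)=1$, induction gives $\kappa(n)\le n^{3A}$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{th:dismantle}.}
Treat the components of $G\in\Omega_n$ one after another. In each, choose a vertex $v$. The components left by deleting $v$ are branches; erase them one at a time by $n$-runs, and then delete $v$. Fix one such dismantling for every $G$. It keeps connected graphs connected.

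To recover $G$ from a term, we undo the current erasure, attach a 1-piece at $v$, and add a disjoint planar graph. By Lemmas~\ref{le:mass} and~\ref{le:cost} and Proposition~\ref{prop:GN}, this costs $n^{O(1)}$. So the graphs whose dismantling contains a given graph $H$, on a given $k$-subset of $[n]$, have total weight at most
$$
n^{O(1)}(n-k)!\,\rho^{k-n}w(H).
$$
Summing over the $\binom nk$ subsets and dividing by $w(\Omega_n)$, we obtain for $H\in\Omega_k$
\begin{equation}\label{eq:visit}
\Pr\{\text{the dismantling of $G$ visits $H$}\}\le n^{O(1)}\,\frac{\rho^kw(H)}{k!}.
\end{equation}
Finally, $\rho^kw(H)/k!=O(\pi_k(H))$ by Proposition~\ref{prop:GN}. \qed

\section{Mixing on the sphere}\label{sec:sphere}

A contraction may move a linear number of edges. We first show that the dynamics can imitate it at polynomial cost, on any surface. An \emph{operation} on $\Omega=\Omega_n(S)$ is the deletion of an edge, an insertion that stays in $\Omega$, or the contraction of a vertex $u$ into a neighbour $v$, where $uv$ lies in no triangle. Here $u$ is kept as an isolated vertex. Given $f$, let
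$$
\Phi_m(J)=\max_{J'}\,(f(J)-f(J'))^2,
$$
where $J'$ ranges over the graphs in $\Omega$ from which $J$ can be reached by at most $m$ operations.

\begin{lemma}\label{le:phi}
For fixed $m$, we have $\sum_{J\in\Omega}w(J)\Phi_m(J)\le n^{O(1)}\cE(f)$.
\end{lemma}

\begin{proof}
To contract $u$ into $v$, fix an embedding and list the neighbours of $u$ in cyclic order as $v,u_1,\dots,u_r$. For $i=1,\dots,r$, delete $uu_i$ and insert $vu_i$. Then delete $uv$. Each exchange slides the end of an edge along $uv$, so we stay in $\Omega$. Every intermediate graph determines the contracted graph, once we are given $u$, $v$ and the edge in transit.

For each $J$ choose one maximizing $J'$. We obtain a path of $O(n)$ single-edge changes from $J'$ to $J$, along which the number of edges is $e(J)+O(1)$. A graph on this path determines $J$ once we also list the remaining operations. So every graph lies on at most $n^{O(1)}$ of the chosen paths. Apply the Cauchy--Schwarz inequality along each path and sum over $J$.
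\end{proof}

\noindent\emph{Proof of Theorem \ref{th:main}.}
Expectations are taken under $\pi_n$. Let $\bar f(G)$ be the average of $f$ over all relabellings of $G$. Then
$$
\operatorname{Var}f=\Ex(f-\bar f)^2+\operatorname{Var}\bar f,
$$
and $\cE(\bar f)\le\cE(f)$ by convexity. By the spectral gap of random transpositions \cite{DSh},
$$
\Ex(f-\bar f)^2\le\sum_\sigma\Ex\bigl(f(G)-f(\sigma G)\bigr)^2,
$$
where $\sigma$ runs over transpositions.

Let $\sigma=(u\,v)$. A planar graph on at least three vertices has a vertex $q\ne u,v$ of degree at most five. Delete its edges. Insert $uq$ and contract $u$ into $q$; in the same way move $v$ to $u$, and then $q$ to $v$. Finally insert the edges of $\sigma G$ at $q$. This reaches $\sigma G$ from $G$ in at most $16$ operations. Hence $\Ex(f-\bar f)^2\le n^2\,\Ex\Phi_{16}$.

By Lemma~\ref{le:phi}, inequality (\ref{eq:poincare}) will follow if we prove
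\begin{equation}\label{eq:inv}
\operatorname{Var}f\le n^{O(1)}\,\Ex\Phi_2
\end{equation}
for functions $f$ invariant under relabelling. For such $f$, the function $\Phi_2$ is invariant too.

Let $G$ have law $\pi_n$, and let $G'$ be an independent sample of $\pi_n$ conditioned to be connected. Since $\operatorname{Var}f\le\Ex(f(G)-\mu)^2$ for every constant $\mu$, we have
$$
\operatorname{Var}f\le\Ex\bigl(f(G)-f(G')\bigr)^2 .
$$
We move a graph $H$ forwards along the dismantling of $G$, and a graph $H'$ backwards along that of $G'$, starting from $(G,\emptyset)$. If $H$ is non-empty and the two graphs have $n$ vertices in total, we move $H$. Otherwise we move $H'$. The total is always $n$ or $n-1$, and we arrive at $(\emptyset,G')$ after $O(n)$ moves.

Let $J(H,H')$ be the disjoint union of $H$ and $H'$, with an isolated vertex added when the total is $n-1$. Up to relabelling, one of any two consecutive graphs $J(H,H')$ is reached from the other by at most two operations. Therefore
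$$
\bigl(f(G)-f(G')\bigr)^2\le O(n)\sum_{(H,H')\text{ met}}\Phi_2(J(H,H')).
$$
The probability of being connected is bounded below, so (\ref{eq:visit}) holds for $G'$ as well. By independence,
$$
\operatorname{Var}f\le n^{O(1)}\rho^n
\sum_{k+k'\in\{n-1,n\}}\frac1{k!\,k'!}\sum_{H,H'}w(H)w(H')\,\Phi_2(J(H,H')),
$$
where $H\in\Omega_k$, and $H'\in\Omega_{k'}$ is connected or empty.

There are $n!/(k!\,k'!)$ ways to choose disjoint label sets in $[n]$ for $H$ and $H'$. A graph $J\in\Omega_n$ then arises at most $(n+1)^2$ times, since it suffices to specify the component $H'$ and the added vertex. So the right-hand side is at most
$$
n^{O(1)}\frac{\rho^n}{n!}\sum_{J\in\Omega_n}w(J)\Phi_2(J).
$$
With Proposition~\ref{prop:GN} this gives (\ref{eq:inv}), and the claims about the edge dynamics follow.

For $y=1$ the edge dynamics is $(I+M)/2$, where $M$ is the original chain. It remains to bound the least eigenvalue of $M$. We have
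$$
\langle f,(I+M)f\rangle=\frac12\sum_{J,J'}\pi_n(J)M(J,J')\bigl(f(J)+f(J')\bigr)^2 .
$$
From any $G$, in at most $34$ moves, we can isolate five vertices and build on them $K_5$ minus an edge. At the resulting graph $M$ stays put with probability at least $n^{-2}$. Thus $f(G)$ is a combination, with coefficients of modulus at most one, of at most $35$ of the terms $f(J)+f(J')$. Each term serves at most $n^{O(1)}$ graphs $G$. The least eigenvalue is therefore at least $-1+n^{-O(1)}$. \qed

\section{Mixing on other surfaces}\label{sec:surf}

We reduce to the planar case by shortening a non-contractible cycle little by little, without losing information.

Let $K$ be a 3-connected graph embedded with face-width $k\ge6$ in a connected surface other than the sphere, and let $Q$ be its angular graph. A shortest non-contractible closed walk in $Q$ has length $2k$. It is a cycle, and distances along it are distances in $Q$; otherwise it would split into two shorter closed walks, one of them non-contractible.

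Choose such a cycle, a black vertex $p$ on it, and the opposite vertex $o$. An orientation near $p$ defines left and right along every path that starts at $p$. Keep the first edge of each half of the cycle, and from there always take the leftmost edge leading closer to $o$. Each half changes by a closed walk of length $2k-2$, which is contractible. We obtain paths $\alpha_0\cdots\alpha_k$ and $\beta_0\cdots\beta_k$ from $p$ to $o$ that again form a shortest non-contractible cycle. They have the following property.
\begin{equation}\label{eq:left}
\text{For $0<j<k$, no edge on the left at $\alpha_j$ or $\beta_j$ leads closer to $o$.}
\end{equation}

Let $3\le i\le k-3$. Slit $Q$ along the path $\alpha_i\cdots p\cdots\beta_i$, and call the result $Q^\circ$. Each of the two paths now has a left and a right copy. One bank of the slit consists of $\alpha^L$ and $\beta^R$, and the other of $\beta^L$ and $\alpha^R$. Identify
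$$
\alpha_j^L=\beta_j^R\quad\text{and}\quad\beta_j^L=\alpha_j^R\qquad(3\le j\le i),
$$
together with the edges between these vertices. This produces two paths, the \emph{seams}, that meet only at $\alpha_i=\beta_i$.

Two hexagonal holes remain. Fill each with a \emph{cap}: a ring of six quadrangles around a smaller hexagon, which contains a vertex joined to three alternate vertices. Call the result $Q_i$. The modification takes place in a disc, so $Q_i$ is a bipartite quadrangulation of the same surface. The unslit parts of the two paths form a non-contractible cycle of length $2(k-i)$.

\begin{lemma}\label{le:fold}
The quadrangulation $Q_i$ is irreducible. The construction can be reversed once a bounded number of vertices, edges and faces of $Q_i$ are marked.
\end{lemma}

\begin{proof}
Call a cycle \emph{short} if its length is at most four. A short cycle of $Q^\circ$ projects to a closed walk of $Q$ that can backtrack only at the ends of the slit. Since $Q$ is irreducible, this walk is the boundary of a face. Two lifts of that boundary could differ only along the whole slit, which is too long. So every short cycle of $Q^\circ$ bounds a face.

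Let $Z$ be a short cycle of $Q_i$ that avoids the interiors of the caps and meets the seams. It consists of seam edges and of \emph{arcs}, which meet the seams only at their ends. For $3\le j,j'\le i$, the distance from $\alpha_j$ to $\beta_{j'}$ in $Q$ is at least six. Hence each arc, seen in $Q^\circ$, has both ends on copies of $\alpha$ or both on copies of $\beta$. If all arcs are of one kind, then $Z$ lifts to a cycle of $Q^\circ$, and it bounds a face.

Suppose that both kinds occur. No arc has length one, since the paths are geodesics and $Q$ has no multiple edges. So $Z$ consists of two arcs of length two, with the same two distinct ends. These ends cannot have the same index, since the projected arcs would then backtrack away from the ends of the slit. Their indices are therefore $j$ and $j+2$, for some $j<i$.

Both arcs leave the end of index $j$ by an edge leading closer to $o$. By (\ref{eq:left}), one leaves from $\alpha_j^R$ and the other from $\beta_j^R$. These are distinct vertices, on different seams, which is a contradiction.

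It remains to consider the caps. Their own short cycles are faces. A path through the interior of a cap between two boundary vertices has length at least three, with equality only along a face of the ring. As there are no multiple edges, every short cycle through the interior of a cap is a face. Thus $Q_i$ is irreducible.

To reverse the construction, mark the caps and delete their interiors. The old distance to $o$ still changes by one along each edge, and each vertex other than $o$ still has a neighbour where it is smaller. So it is also the new distance to $o$. By (\ref{eq:left}), each seam is a leftmost geodesic towards $o$, and it is determined by $o$, its first edge, a choice of side and its last vertex. Cutting the seams and gluing the two banks back together restores $Q$.
\end{proof}

For the induction we allow $S$ to be disconnected. A \emph{simplification} of $S$ is a surface $S'$ obtained by cutting along a non-contractible simple closed curve and filling the holes with discs. We have $\Omega_n(S')\subseteq\Omega_n(S)$. There are finitely many simplifications up to homeomorphism. Each decreases the sum of $2h-1$ over the non-spherical components, where $h$ is the Euler genus.

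\begin{lemma}\label{le:cut}
Suppose $S$ is not a union of spheres. There is a constant $m$ such that, for large $n$, every $G\in\Omega_n(S)$ can be assigned a sequence of $O(n)$ graphs in $\Omega_n(S)$, starting at $G$, with the following properties.
\begin{enumerate}
\item Any two consecutive terms are reached from a common graph by at most $m$ operations each.
\item Every term has $e(G)+O(1)$ edges.
\item Every graph occurs in at most $n^{O(1)}$ sequences.
\item The last term embeds in a simplification of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Graphs on $S$ have bounded average degree. For the second term, isolate twenty vertices by deleting $O(1)$ edges. These \emph{spare} vertices supply all the new vertices used below. Embed the rest of the graph in $S$, and consider a non-spherical component of $S$.

Suppose first that the face-width there is at most five. Choose a non-contractible simple closed curve meeting the graph only at vertices, at most five of them, and split each of these in two along the curve. The new graph misses the curve, so it satisfies (4). Joining the two copies of each vertex and contracting returns the previous graph. This gives (1)--(3).

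Otherwise, by Proposition~\ref{prop:top}, some component of the graph is a decoration of a 3-connected graph $K$ of face-width $k\ge6$. Let $K_i$ be the diagonal graph of $Q_i$. By Lemma~\ref{le:fold} and Proposition~\ref{prop:top}, it is simple, 3-connected and of face-width at least three. The \emph{token} of a vertex of $K$ is its label together with its 1-piece. For $3\le i\le k-3$, define $G_i$ by replacing this component with the following decoration of $K_i$.
\begin{itemize}
\item Edges keep their 2-pieces, and the edges of the caps are bare.
\item Vertices off the slit keep their tokens.
\item For even $j$ with $3<j<i$, the token of $\alpha_j$ goes to $\alpha_j^L$, and that of $\beta_j$ goes to $\beta_j^L$.
\item If $i$ is even, the common end of the seams receives the token of $\alpha_i$. The token of $\beta_i$ waits as a separate component.
\item One copy of each of $\alpha_2,p,\beta_2$ keeps its token. The other copies, and the black vertices inside the caps, are spare vertices.
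\end{itemize}
The sequence continues with $G_3,\dots,G_{k-3}$. The last of these has an embedding of face-width at most three, and we finish by splitting vertices as before. Properties (2) and (4) are clear.

For (1), the term before $G_3$ is reached from $G_3$ by deleting the caps and rejoining the copies of $\alpha_2$, $p$ and $\beta_2$. Now let $i$ be odd and $j=i\pm1$. Then $K_j$ is obtained from $K_i$ by identifying the two vertices $u,v$ that carry the tokens of $\alpha_j,\beta_j$. They lie on a common face, namely the white vertex $\alpha_i=\beta_i$ of $Q_i$.

In $G_i$, put a spare vertex $q$ in the place of $v$ in $K_i$, and join $v$, with its 1-piece, to $q$ by a bridge. Contracting $q$ into $v$ gives $G_i$. Deleting the bridge, inserting $qu$ across the face and contracting $q$ into $u$ gives $G_j$. The edge $qu$ lies in no triangle, because $K_j$ is simple. This proves (1).

For (3), suppose we are given $G_i$ and a vertex of the modified component. By Proposition~\ref{prop:top}, we know $K_i$ and its decoration, and there are boundedly many possibilities for its embedding. Lemma~\ref{le:fold} then gives $K$, up to $n^{O(1)}$ choices. Once the waiting token and the spare vertices are specified, every piece and label can be returned to its place. Listing the edges deleted at the outset recovers $G$.
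\end{proof}

\noindent\emph{Proof of Theorem \ref{th:surface}.}
Let $\mu$ be the mean of $f$ over planar graphs, under $\pi_n$. We prove (\ref{eq:poincare}) with this $\mu$, by induction on $S$. For a union of spheres it was proved in Section~\ref{sec:sphere}.

Otherwise, consider the sequences of Lemma~\ref{le:cut}. By (1), consecutive terms $J,J'$ satisfy
$$
(f(J)-f(J'))^2\le2\Phi_m(J)+2\Phi_m(J').
$$
Apply the Cauchy--Schwarz inequality along each sequence. By (2)--(4), the left-hand side of (\ref{eq:poincare}) is at most
$$
n^{O(1)}\Bigl(\sum_{J\in\Omega_n(S)}w(J)\Phi_m(J)
+\sum_{S'}\sum_{J\in\Omega_n(S')}w(J)(f(J)-\mu)^2\Bigr),
$$
where $S'$ runs over the simplifications of $S$. The first sum is bounded by Lemma~\ref{le:phi}. The others are bounded by induction, since restricting $f$ to $\Omega_n(S')$ does not increase $\cE(f)$. \qed

\section{Concluding remarks}

Rapid mixing does not hold for every minor-closed class. Take $y=1$, and consider the graphs that are either planar or become forests when four vertices are deleted. Those of the second kind number at least $(16e)^nn!/n^{O(1)}$, far more than the planar graphs. The chain can leave the planar graphs only from a graph of both kinds. Such graphs form an exponentially small fraction of the planar graphs, since all but an exponentially small fraction contain many disjoint triangles \cite{MSW}. So the mixing time is exponential. We do not know whether this can happen in a minor-closed class whose excluded minors are all 2-connected.

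We have not tried to optimize the exponents, and the bounds are far too large to compete with the sampler of \cite{Fusy} in practice. Finding the true order of the mixing time remains open.

Our exponents also depend on $y$, and our paths do not preserve the number of edges. Thus the results do not cover the chain that moves one edge at a time among planar graphs with prescribed numbers of vertices and edges. An analogue of Theorem~\ref{th:dismantle} that controls both numbers at once would be a natural next step.

\end{document}
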